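# How Reliable Can a Hash Table Be? Optimal Failure Probabilities for Short and Long Keys

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how small the failure probability of a constant-time, linear-space hash table can be. Kuszmaul (FOCS 2022) achieved $1/n^{n^{1-\epsilon}}$ for keys of $O(\log n)$ bits, and conjectured that no sub-polynomial failure probability is possible for longer keys.

For keys and words of $w=\omega(\log n)$ bits, we disprove this conjecture by achieving failure probability $2^{-w^\kappa}$ for every constant $\kappa$. We also show that $2^{-w^{\omega(1)}}$ is impossible whenever $w=n^{o(1)}$.

For keys of $c\log n$ bits and queries that make $t$ memory probes, where $t$ is a large constant, we show that the optimal failure probability is
$$\exp\left(-n^{\,1-\frac{c-1}{t-\Theta(1)}}\right).$$
The upper and lower bounds differ by an absolute constant number of probes.

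Both lower bounds follow from a theorem of independent interest: tries are essentially optimal among deterministic dictionaries with constant-time operations.

## 1 Introduction

A ***dictionary*** maintains up to $n$ keys, with associated values, under insertions, deletions and queries. A ***hash table*** is a randomized dictionary. It has ***failure probability*** $p$ if, in any fixed sequence of operations, each operation meets its constant time bound with probability at least $1-p$. This paper asks how small $p$ can be for a dictionary that occupies $O(n)$ machine words.

**Past work on small failure probabilities.** Dietzfelbinger and Meyer auf der Heide [6] achieved $p=1/\mathrm{poly}(n)$. Much smaller probabilities were later obtained assuming fully random hash functions [8, 5]. Kuszmaul [12] removed that assumption. For keys of $c\log n$ bits, his *amplified rotated trie* has failure probability $O(1/n^{n^{1-\epsilon}})$. A query descends about $5c/\epsilon$ levels, and on each level it searches a fusion node and possibly an overflow trie.

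That construction needs short keys. For keys and words of $w=\omega(\log n)$ bits, Kuszmaul conjectured that failure probability $n^{-\omega(1)}$ is unattainable [12, Section 4]. The range of interest is $w=n^{o(1)}$, since for $w=n^{\Omega(1)}$ dynamic fusion trees [15] take constant time deterministically.

**Past work on lower bounds.** Yingchareonthawornchai and Zuzic [17] recently proved that $p=0$ is impossible for keys of $2\log n$ bits, and classified the key lengths for which it is possible. Hu, Kuszmaul, Kuszmaul and Liang [11] then showed that deterministic linear-space dictionaries over polynomial universes have complexity $(\log\log n)^{1+o(1)}$.

Failure probabilities are governed by deterministic dictionaries with *more* than linear space. For space $n^{1+\epsilon}$, the lower bound of [17, Theorem 6.6] is $\Omega(\log\log(1/\epsilon))$, whereas a trie takes time $O(1/\epsilon)$. With a union bound, this already excludes $p=\exp(-n^{1-o(1)})$. It leaves a doubly exponential gap in the time needed for $p=\exp(-n^{1-\epsilon})$.

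**This paper: long keys.** We introduce the ***shortcut trie***, which has failure probability $2^{-w^\kappa}$ for every word size $w$ and any constant $\kappa$ (Theorem 4). Already $\kappa=2$ gives $n^{-\log n}$, so the conjecture above is false.

This is the right answer. If keys have $w=\omega(\log n)$ bits and $w=n^{o(1)}$, then every constant-time hash table has $p\ge 2^{-w^{O(1)}}$, even with polynomial space (Corollary 9). For example, lengthening keys from $O(\log n)$ to $\log n\log\log n$ bits changes the optimum from $\exp(-n^{1-\epsilon})$ to $2^{-\mathrm{polylog}\,n}$.

**This paper: short keys.** For keys of $c\log n$ bits, the ***scrambled burst trie*** answers queries with $t$ probes and has
$$p\le\exp\left(-n^{1-(c-1)/(t-C)}\right),$$
where $C$ is an absolute constant (Theorem 7). Conversely, every constant-time, linear-space hash table with $O(\log n)$-bit words and $t$-probe queries has
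$$p\ge\exp\left(-n^{1-(c-1)/(t-1)}\,\mathrm{polylog}\,n\right),$$
even if it is given fully random hash functions (Corollary 9). Thus failure probability $\exp(-n^{1-\epsilon})$ costs exactly $(c-1)/\epsilon+\Theta(1)$ probes per query, for small constant $\epsilon$.

**The optimality of tries.** A trie with $S$ cells and $t$ levels can hold $N$ keys from a universe of size about $N(S/N)^t$. Theorem 8 shows that no deterministic dictionary with $t$-probe queries and constant-time insertions beats this by more than a factor of $w^{O(1)}$, unless $N\le w^{O(1)}$. In particular, space $N^{1+\epsilon}$ and universe size $N^c$ force $t\ge(c-1)/\epsilon$. This bound is for worst-case time, whereas those of [17, 11] allow amortization.

The proof eliminates probes one at a time, using free advice and a set of active keys. This framework comes from Sundar [16], Pătraşcu and Thorup [14], and Yingchareonthawornchai and Zuzic [17]. Appendix B of [11] also organizes probe elimination around three recursive calls and a packing of first-probe maps. What our application requires is an adversary whose number of insertions does not depend on $S$, and which loses only a factor of about $S/N$ in universe size per probe.

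All our results concern constant $t$. For long keys we do not determine the best $\kappa$ as a function of $t$. We also do not optimize the number of random bits or the constant in the space bound.

**Outline.** Section 2 fixes conventions. Section 3 constructs the shortcut trie, and Section 4 uses it to build the scrambled burst trie. Section 5 proves the lower bounds and can be read independently.

## 2 Preliminaries and Conventions

**The machine.** We use a word RAM whose $w$-bit words can hold a key, a value or an address. It has the usual arithmetic and bitwise operations, including multiplication and division. It can draw a random word in unit time, and it has the $O(1)$ word-size-dependent constants used by fusion trees. Operations on $O(w)$-bit integers therefore take constant time.

A ***probe*** reads or writes one memory word. All state between operations is kept in memory. A dictionary may take $O(n)$ time to initialize. Logarithms are binary, and hidden constants may depend on $c,t,\kappa$ unless they are called absolute.

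**Indexes.** An ***index*** of capacity $n$ supports queries and up to $n$ insertions of distinct keys, each with a fixed one-word value. It occupies $O(n)$ initially zero words, and every operation always takes constant time. Queries do not modify it.

An index may ***abort*** an insertion. It then accepts no more keys, but still answers queries on the keys it holds. Its ***abort probability*** is the maximum, over fixed insertion sequences, of the probability that it ever aborts. The $O(1)$ writes of an insertion can be undone, so an index can abort cleanly whenever one of its components does.

The following rebuilding arguments are standard. We give them because we need to count probes.

**Lemma 1.**

*(a) An index of capacity $3n$ with abort probability $p$ yields a linear-space dictionary with failure probability $p$. Its answers are always correct, and a non-failing query makes only an absolute constant number of extra probes.*

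*(b) Suppose there are indexes of all capacities with constant initialization time and abort probability at most $p$. Then there is a* growing *index, which uses $O(1+m)$ words while holding $m$ keys and has abort probability $O(wp)$.*

*Proof.* (a) Keep the current records in a doubly linked list. An index maps each key to a slot, which points to the key's record or marks it as deleted.

Divide time into periods of $n$ updates. In period $j$, queries consult only an index $I_j$. Each update is applied to both $I_j$ and $I_{j+1}$, and copies one more old record into $I_{j+1}$. It also does a constant amount of the work of clearing and initializing the memory for $I_{j+2}$. Each index receives at most $3n$ keys, in an order independent of its random bits. If $I_j$ has aborted, operations in period $j$ scan the list instead.

(b) Once the current index is half full, start one of twice the capacity and copy two keys into it per insertion. Switch when the current index is full. Memory is taken from a zeroed pool and is never freed. At most $O(w)$ indexes are created. ∎

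**Known tools.** We use four facts. The indexes in the first two can be initialized in constant time.

- **Fusion trees** [15]. For every constant $a$ and every capacity at most $w^a$, there is an index for $O(w)$-bit keys that never aborts.
- **Amplified rotated tries** [12, Theorem 2, with $\epsilon=1/2$]. For large $n$, there is an index of capacity $n$ for $O(\log n)$-bit keys with abort probability at most $2^{-\sqrt n}$. It aborts when its overflow trie would exceed linear space, which is its only way of failing.
- **Codes** [3]. For $\ell=O(w)$, there is a code from $\ell$ bits to $O(\ell)$ bits with minimum Hamming distance $\Omega(\ell)$. It can be evaluated in constant time after $w^{O(1)}$ deterministic preprocessing.
- **Word parallelism** [7]. After $w^{O(1)}$ preprocessing, each of the following takes constant time:
  - moving $g\le w^{1/5}$ prescribed bits of an $O(w)$-bit string to fixed positions in an $O(g^4)$-bit *sketch*;
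  - flagging the nonzero fields of an $O(w)$-bit string divided into equal fields;
  - comparing an $a$-bit string with $g$ prescribed masked patterns, where $ag=O(w)$, and finding the first match or the first mismatch.

## 3 The Shortcut Trie

In this section we construct an index for $w$-bit keys with abort probability $2^{-w^\kappa}$, where $\kappa$ is a positive integer constant.

The usual way to handle long keys is to hash them to short signatures, but a single signature function is too unreliable. We instead give colliding keys a fresh signature function, recursively. This produces a trie in which very few nodes have colliding signatures. The main task is to let a query cross all of those nodes in constant time.

**Parameters.** Let $\lambda=\lceil\log n\rceil$, and let $s$ be the least power of two that is at least $\max(2,\sqrt{w/\lambda})$. Then $w\le s^2\lambda=O(w)$. Put $K=w^\kappa+2$, and let $B=w^{O(1)}$ be an even integer chosen below. We may assume that $w$ is large and that $n\ge\max(B,K^2)$, since otherwise a fusion tree suffices.

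Fix $z\in\{1,s\}$. We will build an index for keys of $O(sz\lambda)$ bits from an index $\mathcal I$ for keys of $O(z\lambda)$ bits.

**Signatures from sampled symbols.** As in Hagerup, Miltersen and Pagh [9], our signatures consist of selected positions of a codeword. By repeating the code of Section 2 a constant number of times, we obtain codewords $\hat x$ of $O(sz\lambda)$ bits with pairwise distance at least $4sz\lambda$. After padding, view $\hat x$ as a matrix of $z$-bit symbols, stored row by row, with $s$ rows and $m=O(\lambda)$ columns.

A ***sample*** chooses one position in each column, uniformly and independently. Suppose that two distinct codewords differ in $d_j$ symbols of column $j$. Then $\sum_j d_j\ge4s\lambda$, so they agree on a sample with probability
$$\prod_j(1-d_j/s)\le e^{-4\lambda}\le n^{-4}.\tag{1}$$

The sampled symbols can be packed into $mz$ bits in constant time. Mask out the other symbols and multiply by $\sum_{j<s}2^{jmz}$. One block of the product is the sum of all rows. There are no carries, since each column retains only one symbol.

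**The trie.** Each node has a parent pointer and a ***bucket*** of at most $B$ keys, stored both in a growing fusion tree and in a list. A node is ***full*** when its bucket has $B$ keys, and only full nodes have children. As in the budget rotated trie of [12], keys never leave their buckets.

When a node $v$ at depth $i$ becomes full, it receives a fresh sample. Let $J_v$ consist of the sampled positions together with all of row $i$. (Rows and depths start at $0$.) The ***label*** of a key $x$ at $v$ is the restriction of $\hat x$ to $J_v$. The index $\mathcal I$ maps each pair (node number, label) to the corresponding child, if it exists. Such a pair has $O(z\lambda)$ bits.

Following labels from the root for as long as possible defines the ***path*** of $x$. To insert $x$, we add it to the last node on its path. If that node is full, we first create the appropriate child and add $x$ there.

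Keys that reach the same node at depth $s$ agree in every row, so they are equal. Hence every full node has depth less than $s$. The $j$-th sample is not needed before insertion $jB$, so samples can be generated in the background.

**Few nodes are bad.** Call a node ***bad*** if it has a full child. The parent of a bad node is also bad. We keep the bad nodes in an append-only list, and abort if their number would reach $K$.

The sample of a bad node fails to distinguish some two input keys. By (1), each sample has this defect with probability at most $n^{-2}$. There are at most $n$ samples, and they are independent. So this kind of abort has probability at most
$$\binom nK n^{-2K}\le2^{-K}.\tag{2}$$

**Crossing the bad nodes.** The next lemma adapts the blind search of [1, 7] to a trie in which different nodes inspect different positions.

**Lemma 2.** *Let $T$ be a nonempty set of fewer than $K$ full nodes, closed under taking parents. In time $w^{O(1)}$, independent of $B$, one can build a* shortcut *that finds the deepest node of $T$ on the path of any key in constant time.*

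*Proof.* Let $g=\lfloor w^{1/5}\rfloor$. For $u\in T$, let $|u|$ be the size of its subtree in $T$. Let $T_u$ consist of the nodes $v$ of that subtree with $|v|>|u|/g$. Then $T_u$ is a tree rooted at $u$ with fewer than $g$ leaves.

Suppose the path of $x$ passes through $u$. We show below how to find the deepest node $v^*$ of $T_u$ on that path in constant time. One query to $\mathcal I$ then gives the next node $u'$ on the path. If it does not exist or is not in $T$, we are done. Otherwise $|u'|\le|u|/g$, and we repeat from $u'$. Starting at the root, this takes $O(\log_gK)=O(1)$ rounds.

*Finding a leaf below $v^*$.* Represent each leaf of $T_u$ by the codeword of one key in its bucket. Build a binary decision tree recursively as follows. Given a set of at least two leaves, let $v$ be their lowest common ancestor. Their representatives do not all agree on $J_v$, so we split the set by a bit of $J_v$ on which they disagree.

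Run this decision tree on $\hat x$. We claim that the current set always contains a leaf in the subtree of $v^*$. If all of its leaves are in that subtree, the next step clearly preserves the claim. Otherwise their lowest common ancestor $v$ is a proper ancestor of $v^*$. Every leaf in the subtree of $v^*$ then agrees with $\hat x$ on $J_v$, and survives the step.

The decision tree tests fewer than $g$ bits in total. We sketch these bits and compare the sketch with one masked pattern per leaf, using $O(g^5)=O(w)$ bits. In constant time this gives a leaf in the subtree of $v^*$. Let $\hat y$ be its representative.

*Finding $v^*$.* Let $v_0,\dots,v_j$, with $j<s$, be the path from the root of the trie to this leaf. Then $v^*=v_i$ for the first $i<j$ such that $\hat x$ and $\hat y$ differ on $J_{v_i}$. If there is no such $i$, then $v^*=v_j$.

Flag the nonzero symbols of $\hat x\oplus\hat y$ to obtain $F=\sum_{r<sm}F_r2^{rz}$, where $F_r\in\{0,1\}$. Since $z$ divides $sm$, it is coprime to $sm+1$. The residues $rz\bmod(sm+1)$ are therefore distinct, and
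$$F\bmod(2^{sm+1}-1)=\sum_{r<sm}F_r\,2^{\,rz\bmod(sm+1)}.$$
This packs the flags, in a fixed order, into $sm+1$ bits. As $s(sm+1)=O(w)$, one parallel comparison against precomputed masks for $J_{v_0},\dots,J_{v_{j-1}}$ finds $i$.

All the data used, over all $u\in T$, can be computed in time polynomial in $K$ and $w$. ∎

**Keeping the shortcut current.** Choose $B=w^{O(1)}$ so that a shortcut, a sample, and the constants for the code can each be built in time $O(B)$. The constants are computed while the root fills.

Divide the insertions into rounds of $B/2$. During each round, we build a shortcut for the nodes that were bad when the round began, and we use it throughout the next round. The shortcut in use thus describes a moment fewer than $B$ insertions ago.

Suppose it returns $v$, and let $v_1,v_2,v_3$ be the next nodes on the path, if they exist. At that earlier moment, $v_1$ was not bad, so $v_2$ was not full, so $v_3$ did not exist. Hence $v_3$ is not yet full, and the path ends there at the latest. If there were no bad nodes, the same holds with the root as $v_1$. We can therefore find the end of any path in constant time.

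**Finding keys in the skipped buckets.** We keep one more fusion tree, the ***stash***. When a node receives its $i$-th key, we copy the $i$-th key of its grandparent into the stash, if the grandparent exists and the key is not there already. Only bad nodes have grandchildren, so the stash holds at most $KB=w^{O(1)}$ keys.

A node with a full grandchild has its whole bucket in the stash. Every node on a path except the last is full. A query therefore only needs to search the stash and the last three buckets on its path.

**Assembling the index.** All operations take constant time, and the space is $O(n)$. The keys given to $\mathcal I$ do not depend on the random bits of $\mathcal I$. Together with (2), this proves the following.

**Lemma 3.** *For $z\in\{1,s\}$, an index for $O(z\lambda)$-bit keys with abort probability $p$ yields an index for $O(sz\lambda)$-bit keys with abort probability at most $p+2^{-K}$.*

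Start from the amplified rotated trie, and apply Lemma 3 first with $z=1$ and then with $z=s$. The resulting index handles keys of $s^2\lambda\ge w$ bits. Its abort probability is at most $2^{-\sqrt n}+2\cdot2^{-K}\le2^{-w^\kappa}$. Lemma 1(a) turns it into a dictionary.

**Theorem 4.** *For every constant $\kappa$, every $n$, and every word size $w\ge\log n$, there is an index for $w$-bit keys with constant initialization time and abort probability at most $2^{-w^\kappa}$. Consequently, there is a dictionary for $w$-bit keys and values that uses $O(n)$ words and performs each operation in constant time with probability at least $1-2^{-w^\kappa}$.*

## 4 The Scrambled Burst Trie

We now consider keys of $\ell=\lceil c\log n\rceil\le w$ bits, for a constant $c>1$, and build an index of capacity $3n$.

We start from a burst trie [10], whose leaves are small dictionaries that are replaced by arrays when they grow too large. We also burst a leaf when its dictionary aborts, so that local bad luck costs only space.

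There is no time to move the keys out of a node that bursts. Searching the keys left behind at every node would multiply the cost of a query by a constant. We avoid this by randomizing the branching, so that few of the keys left at a node belong to any one child.

**Parameters.** Let $h\ge\max(200,12c)$ be an integer constant, and set
$$a=\left\lceil\frac{\ell-\lceil\log n\rceil}{h}\right\rceil,\quad \sigma=2^a,\quad d=2\left\lfloor\frac h{20}\right\rfloor,\quad B=\lceil\sigma^{10/d}\rceil,\quad K=\left\lceil\frac{n}{B\sigma}\right\rceil.$$
Then $\sigma=\Theta(n^{(c-1)/h})$, $0.09h\le d\le0.1h$, and $B\le\sigma$. At initialization we find a prime $q\in[\sigma^8,2\sigma^8]$ by trial division, in time $O(\sigma^{12})=O(n)$.

**Scrambled branching.** Write a key $x$, after padding, as a prefix of $\lceil\log n\rceil$ bits followed by characters $x_1,\dots,x_h\in\{0,\dots,\sigma-1\}$. The prefix addresses a top array of $O(n)$ entries, which represent the nodes at depth $0$.

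A node $v$ at depth $i<h$ has a random ***seed***, consisting of a point $\rho\in\mathbb F_q$ and a polynomial $P$ over $\mathbb F_q$ of degree less than $d$. Let $Y_x$ be the polynomial whose coefficients are the ***tail*** $(x_{i+2},\dots,x_h)$. The node sends $x$ to child number
$$\phi_v(x)=\big(x_{i+1}+P(Y_x(\rho))\big)\bmod\sigma,$$
where field elements are read as integers in $\{0,\dots,q-1\}$.

The tail and $\phi_v(x)$ together determine $x_{i+1}$. By induction, distinct keys that reach the same node at depth $i$ differ in $(x_{i+1},\dots,x_h)$. An entry at depth $h$ therefore corresponds to a single key, and it is either empty or points to that key's value.

A node at depth less than $h$ is of one of three types.

- A ***leaf*** stores keys in a growing index, obtained from Theorem 4 with $\kappa=2$ and Lemma 1(b). A second such index maps each $j$ that occurs to a list $L_v(j)$ of the stored keys with $\phi_v(x)=j$, along with its length. Each list has at most $B$ keys.
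- A ***burst node*** is a former leaf. It keeps its indexes and lists, which no longer change, and it has an array of $\sigma$ entries for its children.
- A ***plain node*** has only an array of $\sigma$ entries. It stays plain forever.

Leaves and burst nodes are called ***containers***.

The array entry for a node holds its type, address and seed. The seed has at most $(d+1)(8a+1)\le0.9ha$ bits. The whole entry thus has at most $(1+0.9(c-1))\log n+O(1)\le w$ bits. Walking the path of a key takes at most $h+1$ probes.

**Insertions.** To ***pave*** the path of a key is to extend it to depth $h$, creating plain nodes at the empty entries above that depth. A burst node is ***unsettled*** at first and later becomes settled. To insert $x$, we walk its path and apply the first applicable rule.

1. *The path meets an unsettled node $v$.* Pave the path of $x$ and store $x$ at depth $h$. If $v$ has a container above it, let $u$ be the nearest one, and let $j$ be the child of $u$ that leads to $v$. Take the next key of $L_u(j)$ that $v$ has not examined, if there is one. If that key's path passes through $v$, pave it too. After $B$ applications of this rule, $v$ becomes settled.
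2. *The path reaches depth $h$.* Store $x$ there.
3. *The path ends at a leaf $v$, or at an empty entry, where we create a leaf $v$.* Try to add $x$ to $v$. If $L_v(\phi_v(x))$ already has $B$ keys, or if one of the indexes of $v$ aborts, undo the attempt. In that case, turn $v$ into an unsettled burst node and apply rule 1.

While a node is unsettled, there are no containers below it, so paving is always possible. Each insertion takes constant time.

**Queries.** Paving ensures that only two containers need to be searched.

**Lemma 5.** *If $x$ is stored in a container $u$, then at most one container lies below $u$ on the path of $x$.*

*Proof.* Suppose that $v$ and $v'$ are the next two containers on the path. The node $v'$ was created as a leaf, which can happen only after $v$ is settled. The lists of $u$ stopped changing before $v$ was created, and each has at most $B$ keys. So $v$ examined $x$ before it became settled, and paved the path of $x$. That path has no container below $v$, a contradiction. ∎

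A query walks its path and remembers the last two containers. Unless it finds a nonempty entry at depth $h$, it searches those containers. The total is $h+O(1)$ probes, with an absolute constant.

**Bounding the space.** The containers' indexes and lists take $O(n)$ words in total. Each burst creates one array and causes at most $2B$ pavings, so it costs $O(B\sigma)$ words.

Call a burst ***early*** if the leaf holds fewer than $M=\lfloor B\sigma/4\rfloor$ keys. Each key is in at most one container, so at most $3n/M$ bursts are not early. We abort the whole index if the number of early bursts would reach $K$. The space is then always $O(n)$.

**Lemma 6.** *For large $n$, the abort probability is at most $2^{-K}$.*

*Proof.* We analyze the process without the global abort. Give each position in the complete trie its own random tape, used for its seed and its indexes. The input and the tapes of a position's proper ancestors determine whether it becomes a leaf, and which sequence of keys is sent to it.

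Condition on these tapes for a leaf $v$. An early burst requires either that an index of $v$ aborts, or that more than $B$ of the first $M$ keys sent to $v$ share a value of $\phi_v$. The first event has probability $O(w2^{-w^2})=O(\sigma^{-4})$.

For the second event, note that two distinct tails collide at $\rho$ with probability at most $h/q$. Except with probability $M^2h/q=O(\sigma^{-4})$, there is no such collision among these keys. Fix a collision-free $\rho$ and a child $j$.

Keys with the same tail go to different children. Hence the number $Z$ of keys sent to $j$ is a sum of $d$-wise independent indicators, one per tail. Each key goes to $j$ with probability at most $2/\sigma$, so $\mathbb E Z\le B/2$. For such sums, with $d\ge4$ even, [4, Lemma 2.3] gives
$$\Pr[|Z-\mathbb EZ|\ge A]\le8\left(\frac{d\,\mathbb EZ+d^2}{A^2}\right)^{d/2}.$$
Taking $A=B/2$ yields $\Pr[Z>B]=O(B^{-d/2})=O(\sigma^{-5})$.

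A union bound over $j$ shows that $v$ bursts early with probability at most some $\pi=O(\sigma^{-4})$. This remains true if field elements are drawn by reducing random $20a$-bit integers modulo $q$, since the seed is then within statistical distance $O(\sigma^{-12})$ of uniform.

Now expose the tapes in order of depth. There are at most $3n$ leaves, and each bursts early with conditional probability at most $\pi$. Since $K\ge n/\sigma^2$, the probability of at least $K$ early bursts is at most
$$\binom{3n}{K}\pi^K\le\left(\frac{3en\pi}{K}\right)^K\le2^{-K}.\qquad∎$$

**The resulting exponent.** We have $K=\Omega(n^{1-(c-1)(1+10/d)/h})$, and
$$\frac{1+10/d}{h}\le\frac{1+120/h}{h}<\frac1{h-120}.$$
Apply Lemma 1(a), and take $h$ to be $t$ minus a suitable absolute constant.

**Theorem 7.** *There is an absolute constant $C$ with the following property. Let $c>1$ be a constant, let $t$ be a sufficiently large constant, and let $n$ be large. For keys of $\lceil c\log n\rceil\le w$ bits, there is a dictionary with $O(n)$ words, constant-time operations and $t$-probe queries whose failure probability is at most*
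$$\exp\left(-n^{1-(c-1)/(t-C)}\right).$$

## 5 Proving Optimality

In this section we work in the cell-probe model, where computation is free. The memory has $S\le2^w$ cells of $w$ bits, and keys come from a universe $X$ of size $U$, with $2\le U\le2^w$. We use only insertions and membership queries. The main result concerns deterministic dictionaries.

**Theorem 8.** *For every $t$ there is an $E$ such that the following holds, with $\Gamma=(2uw)^E$. Suppose that a deterministic dictionary has capacity $N\ge\Gamma$, changes at most $u\ge1$ cells per insertion, and makes at most $t$ probes per query. Then*
$$U\le\Gamma N\,(1+S/N)^t.$$

We pass to randomized dictionaries by a union bound, as in [12, Lemma 3]. The dictionary may have free access to an unlimited random string. Wrong answers and violations of the space bound may also count as failures.

**Corollary 9.** *Let $t\ge2$ be a constant. Consider a dictionary of capacity $n$ with constant-time insertions, $t$-probe queries and failure probability $p$. For large $n$:*

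*(a) If $S=O(n)$, $w=O(\log n)$ and $U\ge n^c$ for a constant $1<c\le t$, then $p\ge\exp(-n^{1-(c-1)/(t-1)}\,\mathrm{polylog}\,n)$.*

*(b) If $S=n^{O(1)}$, $U=2^w$, $w=\omega(\log n)$ and $w=n^{o(1)}$, then $p\ge2^{-w^{O(1)}}$.*

*Proof.* We may assume that $S\ge n$. Here $\Gamma=w^{O(1)}$. Set
$$N=\left\lceil\Gamma\left(1+5S(S/U)^{1/(t-1)}\right)\right\rceil.$$
In case (a), $N\le n^{1-(c-1)/(t-1)}\,\mathrm{polylog}\,n$. In case (b), $S^t\le U$, so $N=w^{O(1)}$. In both cases $\Gamma\le N\le n\le S$, and
$$\Gamma N(1+S/N)^t\le\frac{\Gamma\,2^tS^t}{N^{t-1}}\le\frac{\Gamma\,2^t}{(5\Gamma)^{t-1}}\,U<U.$$
So Theorem 8 excludes a deterministic dictionary of capacity $N$ with the given time and space bounds.

There are at most $2U^N(1+U)\le2^{4wN}$ sequences consisting of at most $N$ insertions followed by at most one query. Draw in advance the shared random string, the coins of the $i$-th insertion for each $i$, and the coins of the query. If $p<2^{-4wN}$, then for some outcome none of these sequences fails at its last operation. Fixing that outcome gives the excluded deterministic dictionary. Hence $p\ge2^{-4wN}$. ∎

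The remainder of the section proves Theorem 8.

### 5.1 Resampling a Distribution

Our adversary repeatedly narrows the distribution from which it draws keys. We first describe how it does so, and what is preserved.

Let $\mu$ be a distribution on $X$, and let $\xi$ be a random distribution on $X$ with $\mathbb E\xi=\mu$. A ***resampling of $\mu$ of width $P$*** is an average $\nu=\frac1P\sum_{i=1}^P\xi_i$ of independent copies of $\xi$. For example, if $\xi$ is a point mass at a random key, then $\nu$ is an empirical distribution.

Fix a map $f:X\to\mathbb R_{\ge0}^S$ with $\|f(x)\|_1\le1$ for all $x$, and an integer $m$. Define
$$f(\mu)=\mathop{\mathbb E}_{x\sim\mu}f(x),\qquad Q(\mu)=\mathop{\mathbb E}_{x\sim\mu}\|f(x)\|_2^2,\qquad \Phi(\mu)=\max_{|W|\le m}\sum_{z\in W}f(\mu)_z.$$
Thus $\Phi(\mu)$ is the largest mass that $f$ sends to any $m$ cells.

**Lemma 10.** *Let $\nu$ be a resampling of $\mu$ of width $P$, and let $\delta>0$. With probability at least $1-2e^{-2\delta^2P}$,*
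$$Q(\nu)\le Q(\mu)+\delta\qquad\text{and}\qquad\Phi(\nu)\le\Phi(\mu)+\sqrt{mQ(\mu)/P}+\delta.$$

*Proof.* We have $\mathbb EQ(\nu)=Q(\mu)$. By independence and Jensen's inequality,
$$\mathbb E\|f(\nu)-f(\mu)\|_2^2\le\frac{\mathbb E\|f(\xi)\|_2^2}{P}\le\frac{Q(\mu)}P.$$
Cauchy–Schwarz gives $\Phi(\nu)\le\Phi(\mu)+\sqrt m\,\|f(\nu)-f(\mu)\|_2$. Hence $\mathbb E\Phi(\nu)\le\Phi(\mu)+\sqrt{mQ(\mu)/P}$.

Changing one $\xi_i$ changes each of $Q(\nu)$ and $\Phi(\nu)$ by at most $1/P$. By McDiarmid's inequality [13], each exceeds its mean by $\delta$ with probability at most $e^{-2\delta^2P}$. ∎

### 5.2 Reduction to a Game

Fix an integer $R\ge\max(u,w)$. A ***player*** assigns a memory to every finite sequence of keys, in such a way that appending a key changes at most $u$ cells. An ***adversary*** inserts keys by appending them, and it sees the memory.

A ***reader*** $A$ of depth $t$ has a set $G_A\subseteq X$ of ***active*** keys. For each active key, it has a decision tree that reads at most $t$ cells and then accepts or rejects.

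A ***test*** is a distribution $\nu$ on $X$, marked positive or negative. For a given memory, the ***error*** of $A$ on a positive test is the $\nu$-mass of the active keys that it rejects. On a negative test, it is the $\nu$-mass of the active keys that it accepts.

The adversary must defeat $2^b$ readers at once, which corresponds to giving the query algorithm $b$ bits of advice. Below, $o(1)$ tends to zero as $R\to\infty$, at a rate that depends only on $t$ and $\alpha$.

**Proposition 11.** *For all integers $t\ge0$ and $\alpha\ge1$, there is an integer $\beta=\beta(t,\alpha)\ge\alpha$ such that the following holds whenever $R$ is large in terms of $t$ and $\alpha$.*

*Let $b\ge1$ be an integer and $\mu$ a distribution on $X$. Let $\mathcal A$ be a family of at most $2^b$ readers of depth $t$, each with $\mu(G_A)\ge R^{-\alpha}$. There is a randomized adversary with the following properties, against any player and after any initial sequence.*

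*(a) It inserts at most $R^\beta b$ keys. It keeps a list of distributions, initially just $\mu$. It extends the list at most $4^t$ times, each time by a resampling, of width at least $b$, of a distribution already on the list. The choice of resampling may depend on the past.*

*(b) With probability $1-o(1)$, it outputs tests from its list such that:*

- *every positive test is supported on inserted keys;*
- *every negative test $\nu$ satisfies $\nu\le(6+S/b)^t\mu$ pointwise;*
- *on the final memory, every $A\in\mathcal A$ has error at least $R^{-\beta}$ on some test.*

*Proof of Theorem 8.* The dictionary defines a player, which ignores repeated keys. Its query algorithm defines a reader of depth $t$ with all keys active, where any writes made by a query are simulated inside the tree.

Let $\beta=\beta(t,1)$, and let $R$ be the maximum of $u$, $w$ and a large constant depending on $t$. Put $b=\lfloor N/R^\beta\rfloor$. If $E$ is large enough, then $b\ge1$, and so $b\ge N/(2R^\beta)$.

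Apply the proposition with $\mu$ uniform, and take a successful run. At most $N$ keys are inserted, so the reader is correct on the final memory. It has no error on positive tests, and it accepts at most $N$ keys. Therefore
$$R^{-\beta}\le\frac NU\,(6+S/b)^t\le\frac NU\,(6+2R^\beta S/N)^t,$$
which gives the theorem for large enough $E$. ∎

### 5.3 Proof of Proposition 11

We use induction on $t$, for all $\alpha$ simultaneously.

**Depth zero.** Insert $R^{2\alpha+1}b$ independent samples from $\mu$, and let $\nu$ be their empirical distribution. Output $\nu$ as a positive test and $\mu$ as a negative test.

A reader of depth zero ignores the memory. If it accepts active keys of $\mu$-mass at least $R^{-\alpha}/2$, it has that much error on the negative test. Otherwise it rejects a fixed set of active keys of $\mu$-mass at least $R^{-\alpha}/2$. By Hoeffding's inequality, this set has $\nu$-mass at least $R^{-\alpha}/4$, except with probability $e^{-Rb/8}$. A union bound over the readers proves the claim with $\beta=2\alpha+1$.

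**The plan for the inductive step.** Let $t\ge1$. We call the adversary for depth $t-1$ three times. Each call is so much shorter than the previous one that its changes to memory fit in the previous call's advice.

The first call defeats readers whose first probes concentrate on few cells. The second defeats readers whose first probes mostly read cells that this call leaves unchanged. Lemma 10 will show that every remaining reader often shares its first probe with one of a few representatives. The third call defeats these readers, using keys on which the representatives' first probes are concentrated.

**Parameters.** Define, in this order,
$$\beta_1=\beta(t-1,\alpha+1),\qquad D=R^{3\beta_1+4},\qquad \beta_3=\beta(t-1,9\beta_1+12),\qquad P=D^5b,$$
$$b_3=2RP,\qquad m_3=R^{\beta_3+1}b_3,\qquad b_2=4Rm_3,\qquad m_2=R^{\beta_1+1}b_2,$$
$$H=R^{\beta_1+1}m_2,\qquad b_1=10RH.$$
Call $i$ uses $b_i\ge b$ in place of $b$. Calls 1 and 2 use $\alpha+1$ in place of $\alpha$, and call 3 uses $9\beta_1+12$.

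Let $M_i$ be the memory after call $i$. By (a), calls 2 and 3 change at most $m_2$ and $m_3$ cells, respectively. None of these parameters depends on $S$.

A ***patch*** assigns contents to some cells. There are at most $(S2^w+1)^j\le2^{3Rj}$ patches on at most $j$ cells. To run a reader *with a patch* is to answer its probes to those cells from the patch.

**Heavy and light readers.** We may assume that every tree begins with a probe. Let $a_A:G_A\to[S]$ give the first cell that $A$ reads. A cell $z$ is ***heavy*** for $A$ if $\mu(a_A^{-1}(z))\ge1/H$. Each reader has at most $H$ heavy cells.

If the keys whose first cell is heavy have mass at least $R^{-\alpha-1}$, call $A$ ***heavy*** and shrink $G_A$ to those keys. Otherwise call $A$ ***light*** and shrink $G_A$ to its other keys. In both cases $\mu(G_A)\ge R^{-\alpha-1}$. Shrinking cannot increase errors, so it suffices to defeat the new readers.

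**The first call.** Consider each heavy $A$, together with each patch on at most $3H$ cells that covers the heavy cells of $A$. Running $A$ with the patch gives a reader of depth $t-1$. There are at most $2^{b+9RH}\le2^{b_1}$ such readers. Call the adversary on this family and $\mu$.

For a heavy $A$, one of these patches records $M_3$ on the heavy cells of $A$ and on the cells where $M_1$ and $M_3$ differ. The patched reader behaves on $M_1$ exactly as $A$ does on $M_3$. So if the call succeeds, every heavy reader has final error at least $R^{-\beta_1}$ on one of its tests.

**The second call.** Consider each light $A$, together with each patch on at most $m_3$ cells. Run $A$ with the patch, and answer its first probe from the known memory $M_1$ whenever the patch does not cover it. This gives at most $2^{b+3Rm_3}\le2^{b_2}$ readers of depth $t-1$. Call the adversary on this family and $\mu$.

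Let $\mathcal L$ be the list of distributions kept by this call, and let $W$ be the set of cells where $M_1$ and $M_2$ differ. Call a light reader $A$ ***anchored*** if
$$\sum_{\nu\in\mathcal L}\nu\big(a_A^{-1}(W)\big)\ge\tfrac12R^{-\beta_1}.\tag{3}$$

Take the patch that records $M_3$ wherever it differs from $M_2$. On every key with $a_A(x)\notin W$, the corresponding reader behaves on $M_2$ exactly as $A$ does on $M_3$. So if the call succeeds, every light reader that is not anchored has final error at least $\frac12R^{-\beta_1}$ on one of its tests.

**Anchored readers have few representatives.** The ***agreement*** of two light readers $A$ and $A'$ is
$$\mu\{x\in G_A\cap G_{A'}:a_A(x)=a_{A'}(x)\}.$$
A set of light readers is ***scattered*** if any two distinct members have agreement less than $1/D$.

**Lemma 12.** *With probability $1-o(1)$, no scattered set contains $D$ anchored readers.*

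*Proof.* Fix a scattered set $\{A_1,\dots,A_D\}$ before the second call. Let $f(x)_z$ be the fraction of indices $j$ for which $x\in G_{A_j}$ and $a_{A_j}(x)=z$. Define $Q$ and $\Phi$ from this $f$, with $m=m_2$.

The quantity $Q(\mu)$ is the average agreement over all ordered pairs of these readers, so $Q(\mu)\le2/D$. Since the readers are light, $\Phi(\mu)\le m_2/H=R^{-\beta_1-1}$.

The second call makes at most $k=4^{t-1}$ resamplings, each of width at least $b_2\ge D^3b$. Apply Lemma 10 to each of them, conditioned on the past, with $\delta=1/D$. Except with probability $2ke^{-2Db}$, every $\nu\in\mathcal L$ satisfies $Q(\nu)\le(k+2)/D$ and
$$\Phi(\nu)\le R^{-\beta_1-1}+k\left(\sqrt{\frac{(k+2)R^{\beta_1+1}}{D}}+\frac1D\right)\le2R^{-\beta_1-1}.$$
In that case, for large $R$,
$$\sum_{\nu\in\mathcal L}\Phi(\nu)\le2(k+1)R^{-\beta_1-1}<\tfrac12R^{-\beta_1}.$$

If all the $A_j$ were anchored, then averaging (3) over $j$ would contradict this, because $|W|\le m_2$. There are at most $2^{bD}$ sets to consider, and $2^{bD}\cdot2ke^{-2Db}=o(1)$. ∎

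Choose a maximal scattered set $A_1,\dots,A_r$ of anchored readers. If $r\ge D$, the adversary stops. Otherwise, every anchored reader has agreement at least $1/D$ with some $A_j$. This follows from maximality, or, for the $A_j$ themselves, from $R^{-\alpha-1}\ge1/D$.

**Concentrating the first probes.** Call a pair $(j,z)$ ***large*** if the set $F_{j,z}=a_{A_j}^{-1}(z)$ has $\mu$-mass at least $1/(2DS)$. For each $j$, the sets $F_{j,z}$ that are not large have total mass at most $1/(2D)$.

Define a random distribution $\xi$ as follows. For each large pair, with probability $\mu(F_{j,z})/(2D)$, *select* the cell $z$ and let $\xi$ be $\mu$ conditioned on $F_{j,z}$. These mutually exclusive outcomes contribute at most $\mu/2$ to $\mathbb E\xi$, pointwise. With the remaining probability, select no cell and let $\xi$ be the distribution $\xi_0$ that makes $\mathbb E\xi=\mu$. Since $\xi_0\le2\mu$, we always have $\xi\le2DS\mu$.

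Let $\mu'$ be the resulting resampling of width $P$, and let $Z$ be the set of selected cells, so that $|Z|\le P$. We claim that, with probability $1-o(1)$,
$$\mu'\big(a_A^{-1}(Z)\big)\ge D^{-3}\quad\text{for every anchored }A,\tag{4}$$
$$\mu'\le(6+S/b)\,\mu.\tag{5}$$

For (4), let $Y=\xi(a_A^{-1}(z))$ if a cell $z$ is selected, and $Y=0$ otherwise. Take a representative $A_j$ that has agreement at least $1/D$ with $A$. Then
$$\mathbb EY\ge\frac1{2D}\sum_{z:\,(j,z)\text{ large}}\mu\big(a_A^{-1}(z)\cap F_{j,z}\big)\ge\frac1{2D}\left(\frac1D-\frac1{2D}\right)=\frac1{4D^2}.$$
The left side of (4) is at least the average of $P$ independent copies of $Y\in[0,1]$. By Hoeffding's inequality, that average is at least $1/(8D^2)\ge D^{-3}$, except with probability $e^{-Db/32}$. A union bound over the readers proves (4).

For (5), fix a key $x$ with $\mu(x)>0$. The variables $\xi_i(x)/(2DS\mu(x))$ are independent and lie in $[0,1]$, and their sum has mean $P/(2DS)$. Let $\tau=3P/(DS)+3R$, which is at least six times this mean. By a Chernoff bound, the sum exceeds $\tau$ with probability at most $2^{-\tau}\le2^{-3R}$. If it does not, then
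$$\mu'(x)\le\frac{2DS\tau}{P}\,\mu(x)=\left(6+\frac{6RDS}{P}\right)\mu(x)\le(6+S/b)\,\mu(x).$$
A union bound over the at most $2^R$ keys proves (5). If (4) or (5) fails, the adversary stops.

**The third call.** For each anchored $A$ and each assignment of contents to $Z$, run $A$ with that patch on the active set $a_A^{-1}(Z)$. This gives at most $2^{b+wP}\le2^{b_3}$ readers of depth $t-1$. By (4), their active sets have $\mu'$-mass at least $R^{-(9\beta_1+12)}$. Call the adversary on this family and $\mu'$.

One of the patches agrees with $M_3$ on $Z$. So if the call succeeds, every anchored reader has final error at least $R^{-\beta_3}$ on one of its tests.

**Completing the induction.** Output the tests of all three calls. With probability $1-o(1)$, the adversary does not stop early and all three calls succeed. Every reader in $\mathcal A$ then has error at least $\min(\frac12R^{-\beta_1},R^{-\beta_3})$ on some test.

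Positive tests are supported on inserted keys. Each negative test is bounded by $(6+S/b)^{t-1}$ times either $\mu$ or $\mu'$. By (5), it is therefore bounded by $(6+S/b)^t\mu$.

In every run there are at most $3\cdot4^{t-1}+1\le4^t$ resamplings, all of width at least $b$. The number of insertions is at most $R^{\beta_1}(b_1+b_2)+R^{\beta_3}b_3$, which is at most $b$ times a power of $R$ that depends only on $t$ and $\alpha$. A large enough $\beta(t,\alpha)$ therefore satisfies both (a) and (b). This proves Proposition 11, and with it Theorem 8. ∎
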